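\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Que}[The]{Question}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Ocal}{\mathcal{O}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\rk}{rk}
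\DeclareMathOperator{\pr}{pr}

\title{Endomorphism rings of simple Jacobians of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Among the orders in number fields that contain an element of trace one, we determine those that are endomorphism rings of complex Jacobians in infinitely many genera. A ring of integers of this kind occurs if and only if its field lies in $\Q(\zeta_p)$ for a prime $p$. The main step applies to every order $R\neq\Z$ in a division algebra: the curves whose Jacobian has endomorphism ring $R$ have bounded gonality, independently of the genus. If the center of the algebra is not abelian over $\Q$, they also have a bounded number of moduli.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth, projective, connected complex curve of genus $g$, with Jacobian $J$. The Jacobian is simple exactly when $\End(J)$ is an order in a division algebra. Mauri \cite{Mau} has recently listed the groups $\Aut(C)$ that arise in this situation, and he points out that there is no such list for the endomorphism algebras.

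In small genus the possibilities are plentiful: every real quadratic order occurs in genus $2$. In large genus a dimension count predicts that a given order $R\neq\Z$ does not occur at all. The prediction fails for some rings, such as $\Z[\zeta_{p^n}]$ \cite{Zar,Mau}. One would like to know all the exceptions.

\begin{Que}\label{que}
Which orders in division algebras are endomorphism rings of Jacobians in infinitely many genera?
\end{Que}

Our answer is phrased in terms of permutation groups.

\begin{Def}\label{def:hecke}
Let $G$ be a transitive permutation group on a finite set $X$ with at least two elements, and let $\Lambda\subset\Z[X]$ be the lattice of elements of degree zero. The \emph{Hecke ring} of $G$ is $R(G)\coloneqq\End_G(\Lambda)$. Following Dixon \cite{Dix}, we call $G$ a \emph{QI-group} if $\Lambda\otimes\Q$ is irreducible over $\Q$.
\end{Def}

\begin{The}\label{main}
Let $R$ be an order in a number field $K$, and suppose that $R$ contains an element of trace $1$. The following are equivalent:
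\begin{enumerate}
\item[(i)] there are curves $C$ of arbitrarily large genus with $\End(\Jac(C))\cong R$;
\item[(ii)] $R$ is isomorphic to the Hecke ring of a QI-group.
\end{enumerate}
These conditions imply
\begin{enumerate}
\item[(iii)] $K$ is isomorphic to a subfield of $\Q(\zeta_p)$ for some prime $p$,
\end{enumerate}
and if $R$ is the ring of integers of $K$, all three are equivalent.
\end{The}

\begin{Rem}
The ring of integers of $K$ has an element of trace $1$ whenever $K$ is tamely ramified, and whenever its discriminant is prime to its degree. For example, if $d\equiv1\pmod 4$ is squarefree and $d\ne1$, then $\Z[(1+\sqrt d)/2]$ occurs in infinitely many genera if and only if $|d|$ is prime. The ring of integers of a tamely ramified non-abelian field occurs in only finitely many genera. The rings $\Z[\zeta_{p^n}]$ with $n\ge2$, realized in \cite[Theorem~1.5]{Mau}, show that (i) does not imply (iii) without the hypothesis on the trace.
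\end{Rem}

The hard implication is (i)$\Rightarrow$(ii), because it must account for every curve, including curves that are isolated in moduli. It rests on the next theorem, which needs no hypothesis on traces and allows noncommutative rings.

\begin{The}\label{gon}
Let $R\neq\Z$ be an order in a division algebra. There is a constant $k(R)$ such that every curve $C$ with $\End(\Jac(C))\cong R$ has gonality at most $k(R)$.
\end{The}

The resulting map to $\PP$ then controls the endomorphisms. We write $\Trd$ for the reduced trace down to $\Q$.

\begin{The}\label{structure}
Let $R\neq\Z$ be an order in a division algebra $D$, with $1\in\Trd(R)$. There is a constant $g(R)$ with the following property. Let $C$ be a curve of genus at least $g(R)$ with $\End(\Jac(C))= R$, and let $G$ be the monodromy group of a map $C\to\PP$ of least degree. Then $G$ is a QI-group, and $R(G)\otimes\Q$ is a maximal subfield of $D$ that embeds in $\Q(\zeta_p)$ for some prime $p$. If $D$ is commutative, then $R=R(G)$.
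\end{The}

For arbitrary orders we obtain a restriction outside a locus of bounded dimension.

\begin{The}\label{moduli}
Let $R$ be an order in a division algebra $D$. Suppose that $D$ is not the endomorphism algebra of an irreducible rational representation of a finite group. This holds, for instance, if the center of $D$ is not abelian over $\Q$. Then there is a constant $c(R)$ such that every curve with $\End(\Jac(C))\cong R$ can be defined over a field of transcendence degree at most $c(R)$. In particular, for every $g$, an irreducible subvariety of $\mathcal M_g$ whose very general member has this endomorphism ring has dimension at most $c(R)$.
\end{The}

The constructive half of Theorem~\ref{main} is supplied by the following result.

\begin{The}\label{exist}
For every transitive permutation group $G$ of degree at least $2$, there are covers $C\to\PP$ of arbitrarily large genus with monodromy group $G$ and $\End(\Jac(C))=R(G)$.
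\end{The}

We stress that the constants above depend on the order $R$, and not only on $R\otimes\Q$. For noncommutative orders, and for orders with no element of trace $1$, our theorems give necessary conditions but not a complete answer to Question~\ref{que}.

\subsection{Relation to the existing literature}

Ellenberg \cite{Ell} showed that Hecke algebras of branched covers give a general source of endomorphisms, which includes the examples of Mestre \cite{Mes} and Tautz--Top--Verberkmoes \cite{TTV}. The metacyclic groups that we use for the subfields of $\Q(\zeta_p)$ come from his work. Theorem~\ref{structure} is a converse: for commutative orders with an element of trace $1$, his construction is the only one in large genus. Exact endomorphism rings or algebras of explicit families were computed by Zarhin \cite{Zar}, by Cantoral-Farf\'an--Lombardo--Voight \cite{CLV} and by Mauri \cite{Mau}. Theorem~\ref{exist} is a variant of results of Boggi--Looijenga \cite{BoL} and Landesman--Litt--Sawin \cite{LLS} on very general Galois covers. We include a short proof because we need the integral statement.

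In the other direction, Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT} proved that a family of curves with $\End(J)\neq\Z$ has at most $2g-2$ moduli. For the rings to which it applies, Theorem~\ref{moduli} replaces this bound by a constant. In a recent preprint, Chen \cite{Che} announces the Coleman--Oort conjecture for $g\ge1000$. That statement concerns special subvarieties contained in the Torelli locus, whereas ours concern all the curves with a prescribed endomorphism ring. The classical results that pass from an endomorphism of small norm to the geometry of a single curve are Torelli's theorem and Welters' description of curves of twice the minimal class \cite{Wel}.

\subsection{Methods}

An endomorphism $\alpha$ gives curves $\varphi\colon T\to J$ whose degree is at most a constant times $g$. The Fourier--Mukai transform \cite{Muk} attached to $\varphi$ turns line bundles on $T$ into \emph{Picard bundles} on $C$. Ein and Lazarsfeld \cite{EL} studied the stability of such bundles for Abel--Jacobi curves, in rank greater than $g$. We use them in bounded rank, and we show that they must be unstable.

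If they were nearly semistable, they would produce bundles of slope at most $\delta g$ with at least a constant times $\delta^2g$ sections per unit of rank. On the other hand, tensoring repeatedly with a sum of two Picard bundles of opposite degrees hardly moves the slopes, while it forces new sections to appear. This gives an upper bound of order $\delta^3g$, which is a contradiction for small $\delta$.

Instability yields a correspondence of bounded degree that induces a non-scalar endomorphism $\beta$. Since the minimal polynomial of $\beta$ has no rational root, evaluating it on the correspondence produces a rational function of bounded degree. We control the effect of twisting on sections by intersecting curves in $C\times C$ with the diagonal. This idea goes back to Lazarsfeld's bounds for Seshadri constants of Jacobians \cite{Laz}.

Sections~\ref{sec:picard} and~\ref{sec:gon} carry out this argument. Section~\ref{sec:rings} proves Theorems~\ref{structure} and~\ref{moduli}, and Section~\ref{sec:exist} proves Theorems~\ref{exist} and~\ref{main}. The classification of finite simple groups enters only through Theorem~\ref{QI}.

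\section{Preliminaries}

We work over $\C$. Abstract curves are smooth, projective and connected, while a curve on a surface is only required to be integral. The letter $C$ always denotes a curve of genus $g\ge2$, and $J$ its Jacobian. We write $\End^0(J)=\End(J)\otimes\Q$, and $\Tr_J$ for the trace on $H^1(C,\Q)$.

\subsection{Correspondences}

Let $T$ be a curve and let $\pi_1,\pi_2$ be the projections of $T\times C$. For a line bundle or divisor $M$ on $T\times C$, write $M_x$ and $M_y$ for its restrictions to $\{x\}\times C$ and $T\times\{y\}$, and $d_1(M)$ and $d_2(M)$ for their respective degrees. It induces $u_M\colon\Jac(T)\to J$ by $x\mapsto M_x$, and the adjoint $u_M^\dagger$ by $y\mapsto M_y$. The form $\langle u,v\rangle=\frac12\Tr_J(uv^\dagger)$ on $\Hom(\Jac(T),J)$ is positive definite, and
\begin{equation}\label{trace}
M\cdot M'=d_1(M)d_2(M')+d_2(M)d_1(M')-2\langle u_M,u_{M'}\rangle;
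\end{equation}
see \cite[\S11.5]{BL}. Put $N(u)=\langle u,u\rangle$ and $N(M)=N(u_M)$. The identity of $J$ has $N=g$. The Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{GRR}
\deg R\pi_{2*}M=-N(M)+d_1(M)\,\chi(T,M_y).
\end{equation}

A morphism $\varphi\colon T\to J$ corresponds to a line bundle $L$ on $T\times C$ with $L_x=\varphi(x)$, normalized to be trivial on some $T\times\{y_0\}$. We set $N(\varphi)=N(L)$. The derivative $\varphi'(x)\in H^1(C,\Ocal_C)$ is defined up to a nonzero scalar.

\begin{Lem}\label{basis}
Let $R$ be an order in a division algebra $D$. There is a constant $m$ such that, whenever $\End(J)=R$, the ring $R$ has a $\Z$-basis of elements $\alpha$ with $N(\alpha)\le mg$.
\end{Lem}
\begin{proof}
Let $n=\dim_\Q D$. Since $H^1(C,\Q)$ is free over $D$, we have $\Tr_J=(2g/n)\Tr_{D/\Q}$, where $\Tr_{D/\Q}$ is the trace of the regular representation. The form $\Tr_{D/\Q}(\alpha\beta^\dagger)$ on $R$ is integral and positive definite. As $\dagger$ preserves $R$, its determinant is, up to sign, that of $\Tr_{D/\Q}(\alpha\beta)$, which depends only on $R$. By Hermite's reduction theory the form has a basis of bounded length.
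\end{proof}

The next lemma holds over any algebraically closed field of characteristic $0$.

\begin{Lem}\label{CS}
Suppose that $J$ is simple, and let $f\colon C\to\PP$ be a map of least degree $k$. Then the monodromy group of $f$ is primitive, and every rational function on $C$ of degree at most $g/k$ is a rational function of $f$.
\end{Lem}
\begin{proof}
As $J$ is simple, every curve dominated by $C$ with degree greater than $1$ is rational (compare \cite[Lemma~2.1]{Mau}). By minimality, $f$ has no nontrivial factorization. If $h$ is not a rational function of $f$, then $f$ and $h$ therefore generate the function field, and $g\le(k-1)(\deg h-1)$ by the Castelnuovo--Severi inequality \cite[Theorem~3.11.3]{Sti}.
\end{proof}

\subsection{Vector bundles}

The \emph{slopes} of a vector bundle $W$ on $C$ are the slopes of its Harder--Narasimhan factors, each repeated as often as the rank of the factor. In characteristic $0$, the slopes of $W\otimes W'$ are the sums of a slope of $W$ and a slope of $W'$ \cite[Theorem~3.1.4]{HL}.

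For a coherent sheaf $\mathcal F$, let $\deg^+\mathcal F$ be the largest degree of a subsheaf. For a bundle, this is the sum of the positive slopes. We have
\begin{equation}\label{h0}
h^0(\mathcal F)\le\deg^+\mathcal F+\rk\mathcal F.
\end{equation}
Indeed, the subsheaf generated by the global sections contains a trivial bundle with torsion quotient, and the length of that quotient is the degree of the subsheaf.

For $\xi\in J$, we measure the loss of sections under twisting by
\[
\rho(\xi)\coloneqq\sup_W\frac{h^0(W)-h^0(W\otimes\xi)}{\rk W},
\]
where $W$ runs over all nonzero vector bundles on $C$.

\begin{Lem}\label{twist}
Let $\varphi\colon T\to J$ be a morphism, and let $\mathcal D\ne0$ be an effective divisor on $T$ contained in the scheme $\varphi^{-1}(0)$. Then $\rho(\varphi(x))\le N(\varphi)/\deg\mathcal D$ for all $x\in T$.
\end{Lem}
\begin{proof}
Let $W$ have rank $r$, and let $Y$ be a reduced divisor of large degree on $C$. The map of vector bundles
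\[
\pi_{1*}\bigl(L\otimes\pi_2^*W(Y)\bigr)\longrightarrow\pi_{1*}\bigl(L\otimes\pi_2^*W(Y)|_{T\times Y}\bigr)
\]
has cokernel $\mathcal R=R^1\pi_{1*}(L\otimes\pi_2^*W)$. Its source has degree $-rN(\varphi)$, and its target is a sum of line bundles of degree $0$. Its kernel also embeds in such a sum, by evaluation at many points of $C$. So the image has degree at least $-rN(\varphi)$, and the saturation of the image has degree at most $0$. Hence the torsion of $\mathcal R$ has length at most $rN(\varphi)$.

By base change, $\mathcal R|_{\mathcal D}$ is free of rank $h^1(W)$. The torsion therefore has length at least $(h^1(W)-\rk\mathcal R)\deg\mathcal D$. Finally, $h^0(W)-h^0(W\otimes L_x)\le h^1(W)-\rk\mathcal R$ for every $x$, by semicontinuity and Riemann--Roch.
\end{proof}

\subsection{Permutation groups}\label{sub:perm}

Keep the notation of Definition~\ref{def:hecke}, and let $k=|X|$ and $V=\Lambda\otimes\Q$. The orthogonal projection of $\Z[X]$ to $V$ is the dual lattice $\Lambda^*$. The group $\Lambda^*/\Lambda$ is cyclic of order $k$, with trivial $G$-action.

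Extend $\beta\in R(G)$ by zero on the constant vectors. The entries in one row of its matrix are congruent modulo $\Z$, and by transitivity so are all its entries. Hence $R(G)$ is the ring of $G$-invariant integer matrices modulo the multiples of the all-ones matrix. In particular it is closed under transposition, and $R(G)=\End_G(\Lambda^*)$.

Let $f\colon C\to\PP$ have monodromy group $G$. The orbits of $G$ on $X\times X$ correspond to the components of $C\times_{\PP}C$, and their sum acts as zero on $J$. This defines a ring homomorphism $R(G)\to\End(J)$. It is compatible with the isomorphism $H^1(C,\Q)\cong H^1(\PP,j_*V)$, where $j$ is the inclusion of the complement of the branch locus.

\begin{The}[\cite{Dix,BGLPS}]\label{QI}
A QI-group $G$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $G$ is $2$-transitive;
\item[(b)] $G$ has a regular normal subgroup that is an elementary abelian $p$-group;
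\item[(c)] $G$ has socle $\operatorname{PSL}_2(q)$ and degree $q(q-1)/2$, where $q\ge8$ is a power of $2$ and $p=q-1$ is prime.
\end{enumerate}
\end{The}

\begin{Cor}\label{field}
If $G$ is a QI-group, then $\End_G(V)$ is isomorphic to a subfield of $\Q(\zeta_p)$ for some prime $p$.
\end{Cor}
\begin{proof}
The algebra $\End_G(V)$ is a division algebra, and in case (a) it is $\Q$. In case (b) it lies in the commutant of the regular subgroup, which is a product of copies of $\Q(\zeta_p)$. In case (c), the socle acts on $V\otimes\C$ as the sum of its $(q-2)/2$ irreducible representations of degree $q+1$, each taken once. These are induced from the nontrivial characters of $\mathbb F_q^\times$, so the commutant of the socle is $\Q(\zeta_p+\zeta_p^{-1})$.
\end{proof}

\begin{Lem}\label{lattice}
Let $G$ be primitive, and let $\beta\in\End_G(V)$ satisfy $\beta(\Lambda)\subseteq\Lambda^*$. If $G$ is not cyclic, then $\beta\in R(G)$. If $G$ is cyclic of odd prime order $p$, then $R(G)=\Z[\zeta_p]$ and $\Tr_{\Q(\zeta_p)/\Q}(\beta)\in\Z$.
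\end{Lem}
\begin{proof}
Let $\psi\colon\Lambda\to\Lambda^*/\Lambda$ be induced by $\beta$, and fix $x\in X$. As $\psi$ is $G$-invariant, $\gamma\mapsto\psi(\gamma x-x)$ is a homomorphism on $G$. Its kernel contains the maximal subgroup $G_x$. So either $\psi=0$, or $G_x$ is normal and $G$ is cyclic of prime order $p$. In the cyclic case $\Lambda^*\cong\Z[\zeta_p]$ and $\Lambda=(1-\zeta_p)\Lambda^*$. Thus $\beta\in(1-\zeta_p)^{-1}\Z[\zeta_p]$, which lies in the inverse different when $p$ is odd.
\end{proof}

\section{Picard bundles of small rank}\label{sec:picard}

The aim of this section is the following theorem. Simplicity of $J$ plays no role in it.

\begin{The}\label{key}
For every integer $m\ge1$ there are constants $\varepsilon(m)>0$ and $q(m)$ with the following property. Let $g\ge q(m)$, and let $\varphi\colon T\to J$ be a morphism, with line bundle $L$, such that
\begin{enumerate}
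\item[(1)] the vectors $\varphi'(x)$, for $x\in T$, span $H^1(C,\Ocal_C)$;
\item[(2)] $N(\varphi)\le mg$;
\item[(3)] $\rho(\varphi(x))\le\varepsilon(m)g$ for all $x\in T$.
\end{enumerate}
Then there is an effective divisor $B$ on $T\times C$ with
\[
d_2(B)\le q(m),\qquad N(B)\le4mg,\qquad\langle u_L,u_B\rangle\neq0.
\]
\end{The}

\subsection{Setup}

Fix $\varphi$ satisfying (1) and (2), and put $N=N(\varphi)>0$. For a sheaf $\mathcal F$ on $T$, let $\Phi(\mathcal F)=R\pi_{2*}(\pi_1^*\mathcal F\otimes L)$. The skyscraper sheaf $\Ocal_x$ has $\Phi(\Ocal_x)=L_x$.

Let $a\ge1$. Among the line bundles on $T$ with $\chi=a$, those with $H^1\neq0$ have codimension at least $a+1\ge2$. So for a general line bundle $A$ with $\chi(A)=a$, we have $H^1(T,A\otimes L_y)=0$ for all $y\in C$. Then
\[
E_L(A)\coloneqq\Phi(A)
\]
is a vector bundle of rank $a$ on $C$, of degree $-N$ by \eqref{GRR}. Its slopes are at most $0$, since it embeds in a sum of bundles $L_x$.

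\begin{Def}
We say that $L$ is \emph{balanced in rank $a$} if, for general $A$ with $\chi(A)=a$, all slopes of $E_L(A)$ and of $E_{L^{-1}}(A)$ are at least $-2N/a$.
\end{Def}

We first show that a failure of balance produces the divisor $B$. We then show that $L$ cannot be balanced in all small even ranks.

\subsection{Instability and base curves}

\begin{Pro}\label{unstable}
Let $c\ge1$ be an integer, and suppose that $E_L(A)$ has a slope less than $-N/c$ for general $A$ with $\chi(A)=2c$. Then there is an effective divisor $B$ on $T\times C$ with $d_2(B)<c$ and $N(L(-B))<N$.
\end{Pro}
\begin{proof}
For general $A$ with $\chi(A)=a\ge c$, let
\[
0\to U(A)\to E_L(A)\to Q(A)\to0
\]
be the step of the Harder--Narasimhan filtration at which $U(A)$ has slopes $\ge-N/c$ and $Q(A)$ has slopes $<-N/c$. These bundles vary algebraically over a dense open set of $A$ \cite[Theorem~2.3.2]{HL}. Let $q_a$ be the rank of $Q(A)$. Since $\deg Q(A)\ge-N$, we have $q_a<c$, and so $U(A)\ne0$.

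\emph{Step 1: the rank stabilizes.} Take a general pair $(A,x)$ and put $A'=A(x)$, so that $(A',x)$ is general too. In the sequence
\[
0\to E_L(A)\to E_L(A')\to L_x\to0
\]
we have $U(A)\subseteq U(A')$ by comparison of slopes, and $U(A')\to L_x$ is nonzero. So $Q(A)\to Q(A')$ is generically surjective, and
\[
c>q_c\ge q_{c+1}\ge\dots\ge q_{2c}>0.
\]
We may therefore fix $a\ge c$ with $q_a=q_{a+1}>0$. Then $Q(A)\to Q(A')$ is injective, that is,
\begin{equation}\label{cap}
U(A)=U(A')\cap E_L(A).
\end{equation}

\emph{Step 2: the base divisor is constant.} Let $B(A)$ be the largest effective divisor on which the evaluation map $\pi_2^*U(A)\to\pi_1^*A\otimes L$ vanishes. The general fiber $\{x\}\times C$ is not a component of $B(A')$, so the inclusion $U(A)\subseteq U(A')$ gives $B(A(x))\le B(A)$. For fixed $A$, the divisor $B(A(x))$ thus takes finitely many values, and so it is independent of the general point $x$. It follows that the rational map $A'\mapsto B(A')$ is constant along general translates of the Abel--Jacobi curve of $T$. The tangent vectors of that curve span the tangent space of $\Jac(T)$, so the map is constant. Call its value $B$, and put $L'=L(-B)$.

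For general $y$ and $A'$, the line bundle $A'\otimes L'_y$ is general of its degree, and it has at least $a+1-q_a>0$ independent sections. Hence $d_2(B)\le q_a<c$. In particular $\chi(A\otimes L'_y)\ge1$, so $H^1(A\otimes L'_y)=0$ for all $y$ when $A$ is general. Put $E'(A)=\pi_{2*}(\pi_1^*A\otimes L')$, and define $E'(A')$ likewise. Then $E'(A')/E'(A)=L'_x$ and $U(A')\subseteq E'(A')$, and \eqref{cap} gives $U(A)=U(A')\cap E'(A)$.

\emph{Step 3: $U(A)=E'(A)$.} The map $\pi_2^*U(A')\to\pi_1^*A'\otimes L'$ vanishes at only finitely many points, so $U(A')\to L'_x$ is surjective. This has two consequences. First, $-d_1(B)=\deg L'_x\ge-N/c$. Second, the map
\[
Q'\coloneqq E'(A)/U(A)\longrightarrow E'(A')/U(A')
\]
is an isomorphism. So, for fixed general $A$, the surjection $\lambda\colon E'(A)\to Q'$ extends to $E'(A(x))$ for general $x$.

As $Q'\subseteq Q(A)$, all slopes of $Q'\otimes (L'_x)^{-1}$ are negative, for every $x\in T$. Hence $(L')^{-1}\otimes\pi_2^*Q'$ has zero direct image under $\pi_1$, and its first higher direct image $\mathcal R$ is locally free. Relative duality for $\pi_2$ and the two Leray spectral sequences give
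\begin{align*}
\Hom(E'(A),Q')&=H^1\bigl(T\times C,\ \pi_1^*(\omega_T\otimes A^{-1})\otimes (L')^{-1}\otimes\pi_2^*Q'\bigr)\\
&=H^0(T,\ \omega_T\otimes A^{-1}\otimes\mathcal R),
\end{align*}
functorially in $A$. Under this identification, the homomorphisms that extend to $E'(A(x))$ are the sections vanishing at $x$. Thus $\lambda$ vanishes at a general point of $T$. So $\lambda=0$, and $Q'=0$.

To conclude, apply \eqref{GRR} to $\pi_1^*A\otimes L'$. Since $Q(A)\ne0$ has negative degree,
\[
-N(L')\ \ge\ \deg E'(A)=\deg U(A)=-N-\deg Q(A)\ >\ -N.\qedhere
\]
\end{proof}

\subsection{An extension class}

Now let $A$ be general with $\chi(A)=-a<0$. By relative duality, $\Phi(A)=P[-1]$ with $P=E_{L^{-1}}(\omega_T\otimes A^{-1})^\vee$. The bundle $P$ has rank $a$ and degree $N$. Let $\mathcal D$ be a reduced divisor on $T$ of degree greater than $a$, chosen before $A$, and put $E_{\mathcal D}=E_L(A(\mathcal D))$.

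For $x\in T$, a generator of $\Ext^1(\Ocal_x,A)$ induces a map $i_x\colon L_x\to P$. A surjection $A(\mathcal D)\to\Ocal_x$ induces a map $e_x\colon E_{\mathcal D}\to L_x$. The inclusion $A\subset A(\mathcal D)$ gives an exact sequence
\begin{equation}\label{ext}
0\to E_{\mathcal D}\to\bigoplus_{z\in\mathcal D}L_z\xrightarrow{\ \sum i_z\ }P\to0,
\end{equation}
whose class we denote by $\eta_{\mathcal D}\in\Ext^1(P,E_{\mathcal D})$.

\begin{Lem}\label{pairing}
The class $e_x\circ\eta_{\mathcal D}\circ i_z\in\Ext^1(L_z,L_x)$ vanishes if $z\neq x$. If $z=x\notin\mathcal D$, it equals $\varphi'(x)$ up to a nonzero scalar.
\end{Lem}
\begin{proof}
The class is the image under $\Phi$ of the composite $\Ocal_z\to A[1]\to A(\mathcal D)[1]\to\Ocal_x[1]$. This composite is zero if $z\ne x$. If $z=x\notin\mathcal D$, it is the class of the nonsplit extension $\Ocal_T/\Ocal_T(-2x)$, because $A\to A(\mathcal D)$ is an isomorphism near $x$. The functor $\Phi$ takes this extension to the first-order deformation of $L_x$ defined by $L$.
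\end{proof}

\subsection{Counting sections}

For a nonzero bundle $W$ on $C$ and a real number $\delta>0$, put
\[
h(W)=\frac{h^0(W)}{g\rk W},\qquad H(\delta)=\sup\{h(W):\text{all slopes of $W$ are at most }\delta g\}.
\]
The function $H$ is nondecreasing, and $H(\delta)\le\delta+1/g$ by \eqref{h0}.

\begin{Lem}\label{lower}
If $L$ is balanced in rank $a$, then $H(4m/a)\ge1/a^2$.
\end{Lem}
\begin{proof}
Take $\deg\mathcal D=2a$. The bundle $E_{\mathcal D}^\vee\otimes P$ has rank $a^2$ and slopes at most $4N/a\le 4mg/a$. Consider the linear map
\[
\Hom(E_{\mathcal D},P)\to H^1(C,\Ocal_C),\qquad u\mapsto\operatorname{tr}(\eta_{\mathcal D}\circ u).
\]
For $x\notin\mathcal D$ it sends $i_x\circ e_x$ to a nonzero multiple of $\varphi'(x)$, by Lemma~\ref{pairing}. By (1) it is surjective, so $h^0(E_{\mathcal D}^\vee\otimes P)\ge g$.
\end{proof}

The next estimate is the main point of the paper.

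\begin{Pro}\label{upper}
Let $0<\delta\le1/4$. There are an even integer $a$ and a real number $\varepsilon>0$, depending only on $m$ and $\delta$, with the following property. If $g\ge1/\delta$, if $\rho(L_x)\le\varepsilon g$ for all $x$, and if $L$ is balanced in rank $a$, then
\[
H(\delta)\le4\delta\,H(2\delta)+4\delta^3.
\]
\end{Pro}
\begin{proof}
Define
\[
\ell=\lceil2a(m+1)/\delta\rceil,\qquad M=\lceil\ell/\delta^3\rceil,\qquad\sigma=\frac{2m}{a}\sqrt{2M+1}.
\]
Since $M$ grows linearly with $a$, we can fix an even $a$ with $\sigma\le\delta^2/2$. Put $\varepsilon=\delta^3/(2M)$.

Choose reduced divisors $\mathcal D$ and $\mathcal D'$ of degrees $2a$ and $a+1$, and then a general $A$ with $\chi(A)=-a$. Put $E=E_{\mathcal D}$ and $E'=E_{\mathcal D'}$. Thus $E'$ is a line bundle of degree $-N$. The bundle $F=E\oplus P$ has rank $2a$ and degree $0$, and its slopes have absolute value at most $2mg/a$. Let $W$ be a bundle with slopes at most $\delta g$, and put
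\[
W_n=W\otimes F^{\otimes n}\qquad(0\le n\le2M+1).
\]

\emph{Step 1: the slopes of $W_n$.} A slope of $W_n$, chosen uniformly at random, has the form $w+S$. Here $w\le\delta g$, and $S$ is a sum of $n$ independent slopes of $F$. So $S$ has mean $0$ and $\mathbb E(S^2)\le\sigma^2g^2$. It follows that
\begin{equation}\label{degplus}
\deg^+W_n+\rk W_n\le(\delta g+\sigma g+1)\rk W_n\le3\delta g\rk W_n.
\end{equation}
In particular $h(W_n)\le1$. Let $W_n^+$ be the part of the Harder--Narasimhan filtration with slopes greater than $2\delta g$. For such a slope we have $S>\delta g\ge1$, and so $w+S+1\le3S\le3S^2/(\delta g)$. By \eqref{h0},
\begin{equation}\label{tail}
h^0(W_n^+)\le(3\sigma^2/\delta)\,g\rk W_n\le\delta^3g\rk W_n.
\end{equation}

\emph{Step 2: most sections lift.} Project one of the $n$ factors $F$ of $W_n$ onto $P$, and apply the connecting homomorphism of \eqref{ext}. This gives a map
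\[
H^0(W_n)\to H^0(W_{n-1}\otimes P)\to H^1(W_{n-1}\otimes E).
\]
By symmetry its rank does not depend on the chosen factor. Write this rank as $\gamma_n\,g\rk W_n$. The long exact sequence of \eqref{ext}, tensored with $W_{n-1}$, shows that
\[
h^0(W_n)=\sum_{z\in\mathcal D}h^0(W_{n-1}\otimes L_z)+\gamma_n\,g\rk W_n.
\]
The bound on $\rho$ now gives $h(W_n)\ge h(W_{n-1})-\varepsilon+\gamma_n$. Hence $h(W_n)\ge h(W)-\delta^3$ for $n\le2M$, and $\gamma_1+\dots+\gamma_{2M}\le2$.

Fix $n$ with $M<n\le2M$ and $\gamma_n\le2/M$, and put $r=\rk W_n$. Let $\Sigma\subseteq H^0(W_n)$ be the common kernel of the maps attached to the last $\ell-1$ factors. Since $(\ell-1)\gamma_n\le2\delta^3$,
\begin{equation}\label{Sigma}
\dim\Sigma\ge\bigl(h(W)-3\delta^3\bigr)gr.
\end{equation}

\emph{Step 3: the cup products of $\Sigma$ span a small space.} Let $I$ be the image of the cup product $H^1(\Ocal_C)\otimes\Sigma\to H^1(W_n)$. We claim that
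\begin{equation}\label{claim}
\ell\dim I\le\dim\Hom(E',W_{n+1}).
\end{equation}
Number the last $\ell$ factors $F$ of $W_{n+1}$ from $1$ to $\ell$. Projecting factor $j$ onto $P$ and composing with $\eta_{\mathcal D'}$ defines
\[
\kappa_j\colon\Hom(E',W_{n+1})\to\Ext^1(E',W_n\otimes E')=H^1(W_n).
\]
Let $s\in\Sigma$, let $x\notin\mathcal D\cup\mathcal D'$, and let $1\le l\le\ell$. Define $s_{l,x}\in\Hom(E',W_{n+1})$ by placing $i_x\circ e_x\colon E'\to P\subset F$ in factor $l$, and $s$ in the remaining factors, in their order. By Lemma~\ref{pairing}, $\kappa_l(s_{l,x})$ equals $\varphi'(x)\cup s$ up to a nonzero scalar.

Now let $j\neq l$. Factor $j$ is one of the last $\ell-1$ factors occupied by $s$. By the definition of $\Sigma$, the component of $s$ along $P$ in this factor is $\sum_{z\in\mathcal D}i_z(s_z)$, for some $s_z\in H^0(W_{n-1}\otimes L_z)$. As $E'$ is a line bundle, the contribution of $z$ to $\kappa_j(s_{l,x})$ is the image under $i_x$ of
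\[
(e_x\circ\eta_{\mathcal D'}\circ i_z)\cup s_z\in H^1(W_{n-1}\otimes L_x).
\]
This is zero by Lemma~\ref{pairing}, because $z\ne x$. Hence $\kappa_j(s_{l,x})=0$. By (1), the image of $(\kappa_1,\dots,\kappa_\ell)$ contains $I^{\oplus\ell}$, which proves \eqref{claim}.

By \eqref{h0} and \eqref{degplus}, the right side of \eqref{claim} is at most $2ar(3\delta g+N)\le2a(m+1)gr$. The choice of $\ell$ gives $\dim I\le\delta gr$.

\emph{Step 4: $\Sigma$ generates a subsheaf of small rank.} Let $W'\subseteq W_n$ be the subsheaf generated by $\Sigma$, and let $r'$ be its rank. Choose $r'$ elements of $\Sigma$ that define an injection $\Ocal_C^{r'}\to W_n$, with cokernel $\mathcal F$. Then $\deg^+\mathcal F\le\deg^+W_n$, so $h^0(\mathcal F)\le3\delta gr$. The exact sequence
\[
H^0(\mathcal F)\to H^1(\Ocal_C)^{r'}\to I
\]
gives $r'g\le4\delta gr$. The image of $W'$ in $W_n/W_n^+$ thus has rank at most $4\delta r$, and its slopes are at most $2\delta g$. Together with \eqref{tail}, this yields
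\[
\dim\Sigma\le h^0(W')\le\bigl(4\delta H(2\delta)+\delta^3\bigr)gr.
\]
Compare with \eqref{Sigma} and take the supremum over $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Let $\delta=1/(10^4m^2)$, and choose an even integer $a_0$ with $4m/\delta\le a_0\le5m/\delta$. Let $(a_1,\varepsilon_1)$ and $(a_2,\varepsilon_2)$ be given by Proposition~\ref{upper} for $\delta$ and for $2\delta$. Put
\[
\varepsilon(m)=\min(\varepsilon_1,\varepsilon_2),\qquad q(m)=\max(1/\delta,a_0,a_1,a_2).
\]
Suppose that $L$ is balanced in the ranks $a_0$, $a_1$ and $a_2$. Starting from $H(4\delta)\le5\delta$, Proposition~\ref{upper} gives $H(2\delta)\le41\delta^2$, and then $H(\delta)\le168\delta^3$. But Lemma~\ref{lower} gives $H(\delta)\ge\delta^2/(25m^2)=400\delta^3$, a contradiction.

So Proposition~\ref{unstable} applies to $L$ or to $L^{-1}$, with $2c\le q(m)$. It gives an effective divisor $B$ with $d_2(B)\le q(m)$ and $N(\pm u_L-u_B)<N(u_L)$ for one of the two signs. This inequality implies $\langle u_L,u_B\rangle\ne0$ and $N(B)\le4N\le4mg$.
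\end{proof}

\section{Bounding the gonality}\label{sec:gon}

In this section we prove Theorem~\ref{gon}. Here and in Section~\ref{sec:rings}, we fix an order $R\neq\Z$ of rank $n$ in a division algebra $D$, and $C$ is a curve with $\End(J)=R$. The words \emph{bounded} and \emph{large}, and the constants implied by $O(\cdot)$, depend only on $R$. Theorems~\ref{gon}, \ref{structure} and~\ref{moduli} are trivial in bounded genus, so we assume that $g$ is large.

Let $\Delta\subset C\times C$ be the diagonal. For a divisor $Z$ on $C\times C$, put $\deg Z=d_1(Z)+d_2(Z)$. Let $\alpha\in R$ satisfy $N(\alpha)\le mg$, with $m$ a bounded integer. For a curve $Z\ne\Delta$ with normalization $T$ and projections $p_1,p_2\colon T\to C$, define
\[
\varphi_Z\colon T\to J,\qquad z\mapsto\alpha\bigl(p_1(z)-p_2(z)\bigr).
\]
It induces $\alpha\circ(p_{1*}-p_{2*})$ on Jacobians. Since $N(\alpha\circ p_{i*})=d_i(Z)N(\alpha)$, we have $N(\varphi_Z)\le2mg\deg Z$. The morphism $\varphi_Z$ vanishes on the pullback of $\Delta$. So if $Z\cdot\Delta>0$, Lemma~\ref{twist} gives
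\begin{equation}\label{rhoZ}
\rho\bigl(\alpha(x-x')\bigr)\le\frac{2mg\deg Z}{Z\cdot\Delta}\qquad\text{for all }(x,x')\in Z.
\end{equation}

\begin{Lem}\label{goodZ}
If $\alpha\neq0$, there is a curve $Z$ of bounded degree such that $\varphi_Z$ satisfies the hypotheses of Theorem~\ref{key}, with a bounded integer in place of $m$.
\end{Lem}
\begin{proof}
Since $J$ is simple, condition (1) holds as soon as $\varphi_Z$ is nonconstant. This is the case whenever $Z\ne\Delta$ meets $\Delta$, because $\alpha$ is an isogeny. Put $\tau=\lfloor\varepsilon(m)g/(2m)\rfloor$.

Suppose first that $Z\cdot\Delta\le\tau\deg Z$ for every curve $Z\neq\Delta$. Let $F_1,F_2$ be fibers of the two projections. Then $\tau(F_1+F_2)-\Delta$ is nef, so $Y=(\tau+1)(F_1+F_2)-\Delta$ is ample. We have $\deg Y=2\tau$ and $Y\cdot\Delta\ge2g$. Every point of $C\times C$ lies on a curve in some linear system $|jY|$. So \eqref{rhoZ} gives $\rho(\alpha(x-x'))\le2m\tau\le\varepsilon(m)g$ for all $x,x'\in C$, and we may take $Z=C\times\{x_0\}$.

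Otherwise, let $Z\ne\Delta$ satisfy $Z\cdot\Delta>\tau d$, where $d=\deg Z$. Adjunction gives $Z^2\ge-(2g-2)d-2$. By \eqref{trace} we deduce $N(Z)\le d^2/4+gd$. Using \eqref{trace} again, and the Cauchy--Schwarz inequality,
\[
(\tau-1)^2d^2\le(Z\cdot\Delta-d)^2\le4gN(Z)\le gd^2+4g^2d.
\]
As $\tau$ grows linearly with $g$, it follows that $d$ is bounded. Thus (2) holds with a bounded integer $m'$ in place of $m$. By \eqref{rhoZ}, we have $\rho(\varphi_Z(z))\le2mg/\tau=O(1)$. This is at most $\varepsilon(m')g$, since $g$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gon}]
Let $\alpha_1\notin\Z$ belong to the basis of Lemma~\ref{basis}, and put $\alpha=n\alpha_1-\Tr_{D/\Q}(\alpha_1)$. Then $\alpha\neq0$, $\Tr_J(\alpha)=0$ and $N(\alpha)=O(g)$. Take $Z$ from Lemma~\ref{goodZ} and $B$ from Theorem~\ref{key}, and set
\[
\beta=(p_{1*}-p_{2*})\circ u_B^\dagger\in R.
\]
Then $N(\beta)=O(g)$, because $p_1$ and $p_2$ have bounded degree. Moreover $\Tr_J(\alpha\beta)=2\langle u_L,u_B\rangle\ne0$, so $\beta\notin\Z$.

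The minimal polynomial $\mu$ of $\beta$ is therefore irreducible, of degree between $2$ and $n$. Each root of $\mu$ is an eigenvalue of $\beta$ on $H^1(C,\C)$ with multiplicity at least $2g/n$. The sum of the squared absolute values of all the eigenvalues is at most $\Tr_J(\beta\beta^\dagger)=O(g)$. So the roots of $\mu$, and hence its integer coefficients, are bounded.

The endomorphism $\beta$ is induced by $y\mapsto p_{1*}B_y-p_{2*}B_y$. Discard the points that do not move with $y$. What remains is a correspondence $\Gamma$ on $C$ whose components are finite over both factors. Each $\Gamma(y)$ is a difference of effective divisors of bounded degree, and the same holds for the correspondence $\mu(\Gamma)$, formed using composition.

Since $\mu(\beta)=0$, the divisors $\mu(\Gamma)(y)$ are all linearly equivalent. They have degree $\mu(\deg\Gamma(y))$, which is nonzero because $\mu$ has no rational root. For general $y$ and $y'$, the divisors $\mu(\Gamma)(y)$ and $\mu(\Gamma)(y')$ are thus nonzero and have disjoint supports. Their difference is the divisor of a nonconstant rational function of bounded degree.
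\end{proof}

\section{Possible endomorphism rings}\label{sec:rings}

Let $f\colon C\to\PP$ be a map of least degree $k$. By Theorem~\ref{gon}, $k$ is bounded. Let $G$ be the monodromy group of $f$, which is primitive by Lemma~\ref{CS}. We use the notation of Section~\ref{sub:perm}.

\begin{Lem}\label{isQI}
The group $G$ is a QI-group.
\end{Lem}
\begin{proof}
A nontrivial normal subgroup of $G$ is transitive, so it fixes no nonzero vector of $V$. Hence every nonzero subrepresentation $V'\subseteq V$ is faithful, and is ramified at all the branch points of $f$. There are at least $2g/k$ of these. The Euler characteristic formula gives
\[
\dim H^1(\PP,j_*V')\ge2g/k-2\dim V'>0.
\]
A nontrivial decomposition of $V$ would therefore give a nontrivial idempotent in $D$.
\end{proof}

By Corollary~\ref{field}, $K_0\coloneqq\End_G(V)$ is a field that embeds in some $\Q(\zeta_p)$. We regard it as a subfield of $D$, so that $R(G)\subseteq R$.

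\subsection{Representing endomorphisms by correspondences}

Let $\Omega$ be an algebraic closure of $\C(t)$. For $s\in\PP(\Omega)$, let $V_s$ be the space of $\Q$-divisors of degree zero supported on $f^{-1}(s)\subset C(\Omega)$. The map
\[
\pr(Y)=Y-\tfrac1kf^*f_*Y
\]
projects the $\Q$-divisors on $C_\Omega$ onto $\bigoplus_sV_s$, and it kills the pullbacks under $f$. If $s$ is nonconstant, then $\Gal(\Omega/\C(s))$ acts on $f^{-1}(s)$ through $G$. In this case $V_s$ is a copy of $V$, with lattices $\Lambda_s\subset\Lambda_s^*$.

\begin{Pro}\label{blocks}
Let $\alpha$ belong to the basis of Lemma~\ref{basis}. There is a $\Gal(\Omega/\C(t))$-equivariant linear map
\[
M=\sum_{s\in S}M_s\colon V_t\to\bigoplus_{s\in S}V_s,
\]
where $S\subset\Omega\smallsetminus\C$ is a set of bounded size, such that:
\begin{enumerate}
\item[(a)] $M_s(\Lambda_t)\subseteq\Lambda_s^*$, and $M(x-x')$ has bounded coefficients for all $x,x'\in f^{-1}(t)$;
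\item[(b)] $x\mapsto M(\pr x)$ defines a correspondence on $C$, with rational coefficients, that induces $\alpha$;
\item[(c)] for $s\in S$, the curve $\Gamma_s\subset\PP\times\PP$ with generic point $(t,s)$ has bounded bidegree.
\end{enumerate}
\end{Pro}
\begin{proof}
The components of $C\times_{\PP}C$ other than $\Delta$ have total degree $2k-2$, and their total intersection number with $\Delta$ is $2g+2k-2$. So one of them, $Z$, satisfies $Z\cdot\Delta\ge(g/k)\deg Z$. Put $j=2mk$. Applying \eqref{rhoZ} to the line bundle $f^*\Ocal(j)$, we find
\[
h^0\bigl(f^*\Ocal(j)\otimes\alpha(x-x')\bigr)\ge j+1-2mk>0\qquad\text{for }(x,x')\in Z.
\]
This is a closed condition, so it holds at the $\Omega$-points of $Z$ as well. Since $G$ is primitive, $Z$ defines a connected graph on $f^{-1}(t)$. By summing along paths, we can represent $\alpha(x-x')$, for all $x,x'\in f^{-1}(t)$, by a divisor $Y_{x,x'}$ that is a difference of effective divisors of bounded degree.

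Simplicity of $J$ and the gonality are unchanged over $\Omega$. By Lemma~\ref{CS}, a principal divisor of bounded size is a pullback under $f$. So $M(x-x')\coloneqq\pr(Y_{x,x'})$ does not depend on the choice of $Y_{x,x'}$, and it satisfies $M(x-x')+M(x'-x'')=M(x-x'')$. It thus defines an equivariant linear map on $V_t$. Its components at constant points $s$ vanish, because $V_t$ has no trivial quotient. Let $S$ be the set of $s$ with $M_s\neq0$. Part (a) is now clear.

A point $x\in f^{-1}(t)$ is a generic point of $C$, and $M(\pr x)$ is fixed by $\Gal(\Omega/\C(x))$. So $M(\pr x)$ is the generic fiber of a $\Q$-divisor on $C\times C$. The divisor
\[
k^2M(\pr x)=\sum_{x'}\bigl(kY_{x,x'}-f^*f_*Y_{x,x'}\bigr)
\]
represents $k\alpha(kx-f^*t)$, which differs from $k^2\alpha(x-x_0)$ by a constant, for fixed $x_0\in C(\C)$. This proves (b).

For (c), let $b=[\C(t,s):\C(t)]$ and $d=[\C(t,s):\C(s)]$. Then $b\le|S|$, as $S$ is Galois stable. Let $\mathcal F_s$ be the field generated by the points of $f^{-1}(s)$, and define $\mathcal F_t$ likewise. These are Galois closures of $f$, of degree at most $k!$ and of genus $O(g)$.

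Take $v\ne0$ in the image of $M_s$, and let $\mathcal F_v\subseteq\mathcal F_s$ be the fixed field of its stabilizer $G_v\subseteq G$. By equivariance, $\Gal(\Omega/\mathcal F_t(s))$ fixes $v$. Hence $\mathcal F_v\subseteq\mathcal F_t(s)$, and this extension has degree at least $d/k!$. By Lemma~\ref{isQI}, $V$ is a summand of $\Q[G/G_v]$, so $\mathcal F_v$ has genus at least $g$. We bound the genus of $\mathcal F_t(s)$ from below by the Riemann--Hurwitz formula, and from above by the Castelnuovo--Severi inequality for the subfields $\mathcal F_t$ and $\C(s)$:
\[
\frac{d(g-1)}{k!}\le\operatorname{genus}\bigl(\mathcal F_t(s)\bigr)\le b\operatorname{genus}(\mathcal F_t)+b\,k!\,d=O(g)+O(d).
\]
Since $g$ is large, $d$ is bounded.
\end{proof}

Let $\alpha_0\in K_0$ be the component $M_t$, with $\alpha_0=0$ if $t\notin S$.

\begin{Lem}\label{orth}
We have $\Tr_J((\alpha-\alpha_0)\beta)=0$ for all $\beta\in K_0$.
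\end{Lem}
\begin{proof}
We may assume that $\beta^\dagger$ is induced by a component $Z$ of $C\times_{\PP}C$. By Proposition~\ref{blocks}, $\alpha-\alpha_0$ is induced by a combination of boundedly many curves, with bounded coefficients. Each of these curves is a component of $(f\times f)^*\Gamma_s$ for some $s\neq t$. This effective divisor has bounded bidegree and does not contain $Z$. By the projection formula, its intersection number with $Z$ is bounded. So $\Tr_J((\alpha-\alpha_0)\beta)=O(1)$, by \eqref{trace}.

On the other hand $k\alpha_0\in R(G)$, so this trace lies in $\frac{2g}{kn}\Z$. As $g$ is large, it is zero.
\end{proof}

\begin{Lem}\label{integral}
We have $\Tr_{K_0/\Q}(\alpha_0)\in\Z$. If $G$ is not cyclic, then $\alpha_0\in R(G)$.
\end{Lem}
\begin{proof}
For $k\ge3$, combine Proposition~\ref{blocks}(a) with Lemma~\ref{lattice}.

Let $k=2$, with hyperelliptic involution $\iota$. Then $\alpha_0\in\frac12\Z$. Modulo pullbacks under $f$, write $Y_{x,\iota x}$ as $Y_1+Y_2$. Here $Y_1$ is effective, is supported on nonconstant points and contains no fiber, while $Y_2$ is a sum of boundedly many distinct Weierstrass points. No other constant points are needed, since $M$ has no constant components.

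The divisor $Y_1$ is determined by $M(x-\iota x)$. It is therefore the generic fiber of an effective divisor $\Gamma$ on $C\times C$, which has bounded bidegree. The multiplicities in $\Gamma$ of $\Delta$ and of the graph of $\iota$ add up to $2|\alpha_0|$. The other components of $\Gamma$ meet $\Delta$ in boundedly many points.

By specialization, $\Gamma(y)+Y_2$ represents $\alpha(y-\iota y)$ up to a multiple of the hyperelliptic class, for every $y\in C$. If $w$ is a Weierstrass point, Lemma~\ref{CS} then shows that $\Gamma(w)+Y_2$ is a pullback. So its multiplicity at $w$ is even. For all but boundedly many of the $2g+2$ points $w$, this multiplicity is $2|\alpha_0|$. Hence $\alpha_0\in\Z$.
\end{proof}

\subsection{Orders with an element of trace one}

\begin{proof}[Proof of Theorem~\ref{structure}]
Let $e$ be the degree over $\Q$ of a maximal subfield of $D$, and let $e_0=[K_0:\Q]\le e$. We have $\Tr_J=(2g/e)\Trd$ on $D$, and $\Tr_J=(2g/e_0)\Tr_{K_0/\Q}$ on $K_0$. By Lemmas~\ref{orth} and~\ref{integral},
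\[
\frac{e_0}{e}\Trd(\alpha)=\Tr_{K_0/\Q}(\alpha_0)\in\Z
\]
for every $\alpha$ in a basis of $R$. Since $1\in\Trd(R)$, we get $e_0=e$. So $K_0$ is a maximal subfield.

Suppose that $D$ is commutative. Then $D=K_0$, and Lemma~\ref{orth} gives $\alpha=\alpha_0$. If $G$ is not cyclic, Lemma~\ref{integral} shows that $R=R(G)$. If $G$ is cyclic, then $R(G)$ is the maximal order of $K_0$, and again $R=R(G)$.
\end{proof}

\begin{Rem}
In the commutative case, none of these curves is isolated. Moving the branch points of $f$ gives a family of curves on whose Jacobians $R(G)$ acts. It has at least $2g/k-3$ moduli, since $f$ is unique up to automorphisms of $\PP$. The endomorphism ring of its very general member embeds in $\End(J)=R(G)$ by specialization, and so equals $R$.
\end{Rem}

\subsection{Arbitrary orders}

\begin{proof}[Proof of Theorem~\ref{moduli}]
Consider the curves $\Gamma_s$ of Proposition~\ref{blocks}, for all $\alpha$ in the basis. Their number and their bidegrees are bounded. So they are defined over an algebraically closed field $k_0\subset\C$ of bounded transcendence degree. If all the branch points of $f$ lie in $\PP(k_0)$, then $C$ is defined over $k_0$. Assume that some branch point $b$ is transcendental over $k_0$. We will show that $D$ is then the endomorphism algebra of an irreducible rational representation of a finite group.

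Let $\Omega_0$ be the algebraic closure of $k_0(t)$ in $\Omega$. Let $\mathbf G$ be the group of $\C$-automorphisms of $\Omega$ that map $\Omega_0$ onto itself, and let $\mathbf N$ be the normal subgroup that fixes $\Omega_0$ pointwise. The group $\mathbf G$ is transitive on $\Omega_0\smallsetminus k_0$, and the stabilizer of $t$ is $\Gal(\Omega/\C(t))$. So the representation
\[
\mathbf V=\bigoplus_{s\in\Omega_0\smallsetminus k_0}V_s
\]
of $\mathbf G$ is induced from $V_t$. As in Proposition~\ref{blocks}(b), each $u\in\End_{\mathbf G}(\mathbf V)$ defines a correspondence $x\mapsto u(\pr x)$, and this construction respects composition. We obtain a homomorphism of algebras $\End_{\mathbf G}(\mathbf V)\to D$. It is surjective, because each map $M$ takes values in $\mathbf V$ and so extends to a $\mathbf G$-endomorphism.

Choose a place of $\Omega$ over $t=b$, with inertia group $I\subset\Gal(\Omega/\C(t))$. As $b$ is transcendental over $k_0$, the field $\Omega_0$ lies in the valuation ring and injects into the residue field. Hence $I\subseteq\mathbf N$. The group $I$ acts trivially on $V_s$ unless $s$ reduces to a branch point, and this happens for only finitely many $s\in\Omega_0$. It acts nontrivially on $V_t$.

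The group $\mathbf N$ acts on each $V_s$ through a finite quotient, so $\mathbf V$ is a semisimple $\Q[\mathbf N]$-module. Choose a simple $\mathbf N$-submodule of $V_t$ on which $I$ acts nontrivially, and let $\mathbf V'\subseteq\mathbf V$ be its isotypic component. By the previous paragraph, $\mathbf V'$ has finite dimension.

The $\mathbf G$-translates of $\mathbf V'$ are isotypic components. Their sum contains $V_t$, which is irreducible under $\Gal(\Omega/\C(t))$, so it is all of $\mathbf V$. By Clifford theory,
\[
\End_{\mathbf G}(\mathbf V)=\End_{\mathbf G'}(\mathbf V'),
\]
where $\mathbf G'$ is the stabilizer of $\mathbf V'$. The group $\mathbf G'$ preserves the lattice of integral divisors in $\mathbf V'$, and also the sum of the squares of the coefficients. So it acts on $\mathbf V'$ through a finite group. Being a simple quotient of $\End_{\mathbf G'}(\mathbf V')$, the division algebra $D$ is the endomorphism algebra of an irreducible constituent of $\mathbf V'$, as claimed.

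Finally, the center of such an algebra is generated by character values, and so it is abelian over $\Q$. The last assertion of the theorem holds because a very general point of a variety of dimension $d$ needs a field of transcendence degree at least $d$.
\end{proof}

\section{Realizing the Hecke rings}\label{sec:exist}

It remains to construct the curves of Theorem~\ref{exist} and to assemble the classification.

\subsection{Setup}

Let $G$ act transitively on $X$. Choose disjoint discs in $\PP$, arranged in $\nu\ge3$ \emph{blocks}, where each block has one disc for each nontrivial element of $G$. Let $\gamma_i$ be the element attached to disc $i$. Let $Y$ be the complement of the discs.

Let $C\to\PP$ be a cover that is trivial over $Y$, with sheets labeled by $X$, and that has two branch points in disc $i$, with monodromy $\gamma_i$ and $\gamma_i^{-1}$. Its monodromy group is $G$, and its genus tends to infinity with $\nu$. We take the branch points in very general position.

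Let $c$ be an oriented simple closed curve in $Y$, with lifts $c^{(x)}$ for $x\in X$. For $v\in V$, put $c\otimes v=\sum_xv_x[c^{(x)}]\in H_1(C,\Q)$. The sum of all the lifts is null-homologous, so the lifts span $c\otimes V$.

Let $c_i$ be the boundary of disc $i$. By the Riemann--Hurwitz formula, the lifts of the $c_i$ cut $C$ into surfaces of genus $0$. They therefore span a Lagrangian subspace $\mathcal L\subset H_1(C,\Q)$. The relations among them are given by the boundaries of the pieces, so
\begin{equation}\label{lag}
\mathcal L=\Bigl(\bigoplus_iV/V^{\gamma_i}\Bigr)\Big/V,
\end{equation}
where $V$ is embedded diagonally.

\begin{Lem}\label{dehn}
Let $c$ be a simple closed curve in $\PP$ that avoids the branch points and has trivial monodromy. Every $\alpha\in\End(J)$ preserves the span of the lifts of $c$ in $H_1(C,\Q)$.
\end{Lem}
\begin{proof}
Since $C$ is very general, the monodromy of the family obtained by moving the branch points acts on the lattice $\End(J)$. It preserves a positive definite form, so it acts through a finite group. The Dehn twist about $c$ is a pure braid, and it lifts to the product of the twists about the lifts of $c$. So $\alpha$ commutes with a power of this unipotent transformation, and hence with its logarithm
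\[
z\mapsto\pm\sum_x\bigl(z\cdot c^{(x)}\bigr)\,[c^{(x)}].
\]
The image of the logarithm is the span of the lifts.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{exist}]
Let $\alpha\in\End(J)$. For each block $b$, let $c_b\subset Y$ enclose exactly the discs of $b$, the enclosed regions being disjoint. Then $c_b\otimes v=\sum_{i\in b}c_i\otimes v$. Since $V^G=0$ and $\nu\ge3$, formula \eqref{lag} has two consequences. The spaces $c_i\otimes V$, for $i$ in any two blocks, are independent. Moreover, $v\mapsto c_b\otimes v$ is injective. By Lemma~\ref{dehn}, there is $\beta_b\in\End(V)$ with $\alpha(c_b\otimes v)=c_b\otimes\beta_bv$.

For $b\neq b'$, form the band sum of $c_b$ and $c_{b'}$ along an arc in $Y$. Its lifts span $\{c_b\otimes v+c_{b'}\otimes v:v\in V\}$. So Lemma~\ref{dehn} shows that $\beta_b=\beta$ does not depend on $b$. Now let the arc pass instead between the two branch points of a disc $i$ in a third block. The span becomes $\{c_b\otimes v+c_{b'}\otimes\gamma_i^{\pm1}v:v\in V\}$, and so $\beta$ commutes with $\gamma_i$. Hence $\beta\in\End_G(V)$.

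As $\alpha$ preserves each $c_i\otimes V$, independence gives $\alpha(c_i\otimes v)=c_i\otimes\beta v$. Thus $\alpha$ agrees on $\mathcal L$ with the element of $\End^0(J)$ defined by $\beta$. A Lagrangian subspace spans the tangent space of $J$ over $\C$, so $\alpha=\beta$. This shows that $\End_G(V)\to\End^0(J)$ is an isomorphism.

The cover is connected on each side of $c_b$. So the lifts of $c_b$ cut $C$ into exactly two pieces, and they span a saturated sublattice of $H_1(C,\Z)$, namely $c_b\otimes\Lambda^*$. Hence $\beta$ preserves $\Lambda^*$, and $\End(J)=R(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $R=\Z$, then $R$ is the Hecke ring of the symmetric group on two letters. For $R\ne\Z$, the implication (i)$\Rightarrow$(ii) follows from Theorem~\ref{structure}. The implication (ii)$\Rightarrow$(i) is Theorem~\ref{exist}, and (ii)$\Rightarrow$(iii) is Corollary~\ref{field}.

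Finally, let $K\subseteq\Q(\zeta_p)$ be the fixed field of a subgroup $U\subseteq\mathbb F_p^\times$, and let $G=\mathbb F_p\rtimes U$ act on $\mathbb F_p$ by affine maps. Then $\Lambda^*\cong\Z[\zeta_p]$, with $\mathbb F_p$ acting by multiplication and $U$ by Galois conjugation. So $G$ is a QI-group, and $R(G)=\Z[\zeta_p]^U$ is the ring of integers of $K$.
\end{proof}

\end{document}
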